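\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,chngcntr}
\theoremstyle{plain}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}

\title{Learning Nonoverlapping Perceptron Networks of Any Depth\\ from Random Examples in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that nonoverlapping perceptron networks, also called read-once threshold formulas, can be learned in polynomial time from random examples under every product distribution on the Boolean cube. The architecture is unknown, the depth and fan-in are unrestricted, the weights are arbitrary real numbers, and the output passes through an unknown monotone link. No margin or nondegeneracy condition is imposed. Earlier polynomial time methods require membership queries, or restrict the gates or the weights. The estimator first builds a tree from moments of constant order and then runs conditional mean regressions along it. The key step is an inequality showing that a unimodal function of a linear index is nearly constant unless it correlates with a quadratic polynomial.
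\end{abstract}

\section{Introduction}

Threshold networks in which every unit has one outgoing connection are among the oldest deep models in learning theory. They are known as nonoverlapping perceptron networks, $\mu$-perceptron networks and read-once threshold formulas. Such a network is a rooted tree whose leaves carry binary covariates $g_i=x_i$, $i=1,\dots,n$. Each internal node $v$ other than the root $o$ is a hidden unit, and the root produces the response:
\begin{equation}\label{model}
g_v=I\Big[\sum_{c\in \mathrm{ch}(v)}w_cg_c\ge\theta_v\Big],\qquad
y=I\Big[u\le G\Big(\sum_{c\in \mathrm{ch}(o)}w_cg_c\Big)\Big].
\end{equation}
Here $\mathrm{ch}(v)$ is the set of children of $v$, the weights and thresholds are real, $u$ is an unobserved uniform variable on $(0,1)$, and $G:\mathbb R\to[0,1]$ is nondecreasing. A step function $G$ gives a deterministic network, with or without random classification noise. With no hidden units, (\ref{model}) is a monotone index model for binary choice as in Han (1987).

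Hancock, Golea and Marchand (1994) learn deterministic networks in polynomial time when the learner may ask for the labels of points of its choice. From random examples under an arbitrary distribution, the problem is cryptographically hard (Kearns, Li, Pitt and Valiant, 1987; Kearns and Valiant, 1994). The natural remaining case is that of random examples with independent covariates, and it has been studied since the early 1990s.

One line of work restricts the gates. Schapire (1994) treats read-once formulas over AND, OR and NOT, and Goldman, Kearns and Schapire (1993) treat majority formulas of logarithmic depth. Golea, Marchand and Hancock (1996) learn simple combinations of nonoverlapping perceptrons with binary weights. The closest result to ours is that of Marchand and Hadjifaradji (1995), who allow constant depth and weights in $\{-1,0,1\}$.

A second line allows arbitrary weights but does not reach polynomial time. Under the uniform distribution, Klivans, O'Donnell and Servedio (2004) learn read-once intersections and majorities of $k$ halfspaces to error $\epsilon$ in time $n^{\mathrm{poly}(\log k,1/\epsilon)}$; see also Kane (2014). For the full class, the best bound we know is $2^{\tilde O(\sqrt n/\epsilon)}$, from the algorithm for monotone functions of Bshouty and Tamon (1996). Recent distribution-free algorithms for compositions of halfspaces take subexponential time (Alman, Patel and Servedio, 2026; Esfandiari and Hajiaghayi, 2026). Guarantees for gradient methods on tree-structured circuits assume a known binary tree and a local correlation condition (Malach and Shalev-Shwartz, 2019).

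This paper resolves the problem for the full class. Theorem \ref{thm:main} estimates $\E[y|x]$ to $L_1$ error $\epsilon$ in time $\mathrm{poly}(n,1/\epsilon)$, with one polynomial for all networks, links and product distributions. To our knowledge, this is new even for read-once intersections of halfspaces under the uniform distribution.

Several ingredients have a history. Reading the shape of a formula from low order statistics goes back to Schapire (1994) and Marchand and Hadjifaradji (1995). Ranking partial inputs by their conditional mean and rounding it is a device of Meka and Zuckerman (2013), used for query learning by Gopalan, Klivans and Meka (2012). Testing a function against a polynomial with the same signs is the argument of Chow (1961). We also use the decomposition of edge-colored graphs, heavy paths (Sleator and Tarjan, 1983) and minimum distance selection (Yatracos, 1985).

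\medskip
\noindent\textbf{Notation:}
Constants in $O(\cdot)$ are absolute. We write $[n]=\{1,\dots,n\}$, $x_X=(x_i)_{i\in X}$, $p_i=\E x_i$, $\chi_i=x_i-p_i$, $\chi_T=\prod_{i\in T}\chi_i$ and $\hat f(T)=\E[f\chi_T]$, and use the same symbols for any other family of independent bits. Increasing means nondecreasing. If $f$ is Boolean and increasing in $x_i$, then the conditional mean of $f\chi_i$ given all other variables is nonnegative, and replacing $x_i$ by an independent copy changes $f$ with probability $2\hat f(\{i\})$. Hence, for increasing $f$,
\begin{equation}\label{resample}
P(\text{resampling }x_X\text{ changes }f)\le 2\sum_{i\in X}\hat f(\{i\}).
\end{equation}
We put $\iota_i=\hat y(\{i\})=\Cov(y,x_i)$ and $m_X=\E[y|x_X]$. The set of leaves below a node $v$ is $M_v$.

\section{The Estimator for a Given Tree}\label{sec:given}

We begin with the simpler case in which a suitable tree is supplied. The following assumption is maintained throughout.

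\begin{assumption}\label{as:data}
An i.i.d. sample of $(x,y)$ from (\ref{model}) is observed. The variables $x_1,\dots,x_n,u$ are independent, and $0<p_i<1$. The network, the link $G$ and the $p_i$ are unknown.
\end{assumption}

\begin{remark}\label{rem:sign}
If $w_c<0$, write $w_cg_c=w_c+|w_c|(1-g_c)$. The complement of a threshold unit is a threshold unit. Working down from the root, we may therefore take all weights to be nonnegative after complementing some covariates. Then $y=f(x,u)$ is increasing in $x$ and $\iota_i\ge0$. We also assume that no hidden unit is constant, since the leaves of a constant unit can be attached to the root with weight zero.
\end{remark}

For $X\subseteq[n]$, write $y=f(a,z)$ with $a=x_X$ and $z=(x_{[n]\setminus X},u)$. We call $X$ \emph{$\gamma$-ordered} if there are real functions $\omega$ and $t$ with
\begin{equation}\label{ordered}
P\big(f(a,z)\ne I[\omega(a)\ge t(z)]\big)\le\gamma .
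\end{equation}
We call $X$ a \emph{$\gamma$-module} if the index $\omega$ can be taken to have values in $\{0,1\}$. Singletons, the empty set and the sets $M_v$ with $v\neq o$ are $0$-modules. A union of sets $M_c$ over some children $c$ of one node is $0$-ordered, with $\omega=\sum w_cg_c$.

A \emph{tree on} $J\subseteq[n]$ is a rooted tree of sets with root $J$ and singleton leaves, in which every other node is partitioned by at least two children.

\begin{assumption}\label{as:tree}
A tree $\mathcal T$ on $J$ and a number $\gamma\in(0,1)$ are given such that: (i) every union of children of one node is $\gamma$-ordered; (ii) if $S_0\supset S_1\supset\dots\supset S_k$ is a downward path and none of $S_1,\dots,S_k$ is a $\gamma$-module, then every union of the sets $S_{j-1}\setminus S_j$, $1\le j\le k$, is $\gamma$-ordered.
\end{assumption}

The true architecture satisfies Assumption \ref{as:tree} for every $\gamma$. The estimator is not told which nodes are modules.

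A \emph{summary} of $X$ is a function $s$ of $x_X$. Its loss is
\[
L(s)=P\big(f(a,z)\ne f(a',z)\big),
\]
where $a,a'$ are copies of $x_X$ that are conditionally independent given $s$, and $z$ is independent of both. Let $K=\lceil1/\gamma\rceil+1$. To \emph{compress} a summary $s$ with at most $K^3$ values, average $y$ within each value of $s$ and round to a uniform grid of $K$ points in $[0,1]$. By Hoeffding's inequality, $\mathrm{poly}(1/\gamma,\log(1/\alpha))$ fresh observations give a summary $\widehat m$ such that $\E|\widehat m-\E[y|s]|\le\gamma$ with probability $1-\alpha$. The next lemma takes this bound as given.

\begin{lemma}\label{lem:loss}
Suppose that Assumption \ref{as:data} holds.

(i) For summaries $s,s'$ of disjoint sets, $L((s,s'))\le L(s)+L(s')$.

(ii) The compression $\widehat m$ of a summary $s$ of $X$ satisfies $\E|\widehat m-m_X|\le L(s)+\gamma$.

(iii) If $X$ is $\gamma$-ordered, every real summary $\widehat m$ satisfies $L(\widehat m)\le2\E|\widehat m-m_X|+4\gamma$.

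(iv) Let $X$ be a $\gamma$-module, and let $\widehat m_l$ be compressions of summaries $s_l$ of $X$. If $\widehat m$ is one of them and $\E(y-\widehat m)^2\le\min_l\E(y-\widehat m_l)^2+2\gamma$, then $L(\widehat m)\le\min_lL(s_l)+O(\sqrt\gamma)$.
\end{lemma}
\begin{proof}See Appendix \ref{appA}.\end{proof}

Parts (ii) and (iii) lose a factor of two at each compression, which would be fatal in a deep tree. Part (iv) loses no factor. We arrange the computation so that each error is doubled only $O(\log n)$ times.

To \emph{pool} summaries of disjoint sets $X_1,\dots,X_r$ with union $X$, take a binary tree in which $X_j$ is a leaf of depth at most $\lceil\log_2(|X|/|X_j|)\rceil$. Such a tree exists by Kraft's inequality. At each internal node, compress the pair of summaries below it.

At every node of $\mathcal T$, call one largest child heavy and the others light. This splits $\mathcal T$ into heavy paths $S_0\supset\dots\supset S_k$, each ending in a singleton. We process the paths from the bottom up, and each returns a summary of its head $S_0$. If $k=0$, this is the covariate itself. Otherwise we proceed as follows, estimating all expectations to within $\gamma$ on fresh data.

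\begin{enumerate}
\item For $1\le j\le k$, pool the light children of $S_{j-1}$ into a summary of $R_j=S_{j-1}\setminus S_j$. For $0\le j<l\le k$, pool $R_{j+1},\dots,R_{l-1}$. An empty pool is constant.
\item Let $s_k$ be the covariate in $S_k$. For $j=k-1,\dots,0$ and each $l>j$, let $s_{j,l}$ be the triple consisting of $s_l$, the summary of $R_l$ and the pool of $R_{j+1},\dots,R_{l-1}$. Compress it to $\widehat m_{j,l}$. Let $s_j$ be the $\widehat m_{j,l}$ with the least estimated mean squared error.
\item Return the $\widehat m_{0,l}$ that minimizes the estimate of
\[
\max_{l',l''}\big|\E[(y-\widehat m_{0,l})\,\mathrm{sign}(\widehat m_{0,l'}-\widehat m_{0,l''})]\big|.
\]
\end{enumerate}
The estimator $\widehat m$ is the summary returned for $J$. If $|J|\le1$, it is the compression of $x_J$.

\begin{theorem}\label{thm:given}
Suppose that Assumptions \ref{as:data} and \ref{as:tree} hold. The estimator takes $\mathrm{poly}(n,1/\gamma,\log(1/\alpha))$ observations and time. With probability at least $1-\alpha$,
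\[
\E|\widehat m-m_J|=O(n^8\sqrt\gamma).
\]
\end{theorem}
\begin{proof}See Appendix \ref{appB}.\end{proof}

\section{Estimation with an Unknown Tree}

The true architecture is not identified. For example, a conjunction of conjunctions can be regrouped freely. We therefore aim only at a tree that satisfies Assumption \ref{as:tree}. The main task is to show that a hidden unit which low order moments fail to locate is close to a conjunction or a disjunction.

\subsection{A Single Threshold Unit}

Let $\xi$ be a vector of at most $n$ independent nonconstant bits, and let $w$ be a vector of nonnegative weights. We call $\xi$ \emph{$\lambda$-balanced} if $\lambda\le1/(10n)$ and all its means lie in $[\lambda,1-\lambda]$. A function of one variable is unimodal if it first increases and then decreases, where either part may be absent.

\begin{lemma}\label{lem:uni}
If $\xi$ is $\lambda$-balanced and $\Gamma$ is a unimodal function of $w^{\mathrm T}\xi$, then
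\[
\E|\Gamma-\E\Gamma|\le\lambda^{-9}\max_{1\le|T|\le2}|\hat\Gamma(T)| .
\]
\end{lemma}
\begin{proof}See Appendix \ref{appA}.\end{proof}

The bound does not depend on the weights. Now fix $d=55$, and split the bits entering a function $h$ into sets $A$ and $B$. Consider the matrix $[\hat h(T_1\cup T_2)]$, with rows indexed by nonempty $T_1\subseteq A$ and columns by all $T_2\subseteq B$, where $|T_1|,|T_2|\le d$. It has rank at most one if $h$ depends on $A$ through a single bit. We call $A$ \emph{$\delta$-separable in $h$} if all its $2\times2$ minors are at most $\delta$ in absolute value. The next lemma needs no balance condition.

\begin{lemma}\label{lem:gate}
Let $h=I[w^{\mathrm T}\xi\ge\theta]$ and $0<\epsilon<1$. Suppose that both $A$ and $B$ are $\delta$-separable in $h$, with $\delta\le(\epsilon/10n)^{300}$. Then there are increasing Boolean functions $g(\xi_A)$ and $g'(\xi_B)$ such that $P(h\ne g\wedge g')\le\epsilon$ or $P(h\ne g\vee g')\le\epsilon$.
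\end{lemma}
\begin{proof}See Appendix \ref{appA}.\end{proof}

\subsection{The Tree Estimator}

Fix a tolerance $\tau$. Estimate each $\Cov(y,x_i)$ to within $\tau/2$, and let $J$ contain the indices whose estimates are at least $3\tau/2$ in absolute value. Complement those with a negative estimate. This agrees on $J$ with the normalization of Remark \ref{rem:sign}, and the other covariates are never used again. We have $\iota_i\ge\tau$ on $J$ and $\iota_i\le2\tau$ off $J$.

For $T\subseteq J$ and distinct $i,k\in J$, define
\begin{gather*}
\Phi(T)=\E\Big[y\prod_{l\in T}(1+\chi_l/2)\Big],\qquad
\Phi_i(T)=\Phi(T\cup\{i\})-\Phi(T\setminus\{i\}),\\
\kappa_{ik}(T)=\frac{\Phi_i(T\cup\{k\})-\Phi_i(T\setminus\{k\})}{\Phi_i(T)\Phi_k(T)} .
\end{gather*}
Thus $\Phi(T)$ is the mean of $y$ under a tilted product distribution, and $\kappa_{ik}=\kappa_{ki}$. Monotonicity gives
\begin{equation}\label{tilt}
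2^{-|T|-1}\tau\le\Phi_i(T)\le1,\qquad \frac12\le\frac{\Phi_i(T\cup\{k\})}{\Phi_i(T\setminus\{k\})}\le\frac32 .
\end{equation}
So all $\kappa_{ik}(T)$ with $|T|\le2d$ can be estimated to within $\tau/n^2$ in time $\mathrm{poly}(n,1/\tau,\log(1/\alpha))$, with probability $1-\alpha$.

For each such $T$, link two pairs if their estimates differ by at most $2\tau/n^2$, and form the connected components. The \emph{color} of a pair $\{i,k\}$ is the list of its components over all $T$. Pairs whose true values agree for all $T$ get the same color. Pairs of the same color have true values within $\tau$ for every $T$.

A nonempty $Z\subseteq J$ is a \emph{clan} if, for each $k\in J\setminus Z$, the pairs $\{i,k\}$ with $i\in Z$ share one color. A clan is \emph{strong} if every clan that meets it either contains it or is contained in it. We use the following form of the decomposition theorem for 2-structures (Ehrenfeucht and Rozenberg, 1990; see McConnell, 1995, for the algorithm).

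\begin{quote}
For any coloring of the unordered pairs of $J$, the strong clans form a tree on $J$ that can be computed in polynomial time. If a union of at least two, but not all, children of a node $S$ is a clan, then $S$ is \emph{complete}: all pairs joining two different children of $S$ have the same color.
\end{quote}

Every union of children of a complete node is a clan. Our estimated tree $\mathcal T$ is the tree of strong clans. In the next two results, all estimates are assumed to be within their tolerances.

\begin{lemma}\label{lem:clan}
(i) For every node $v$ of the network, $J_v=J\cap M_v$ is empty or a clan.

(ii) If $Y\subseteq[n]$ and $Y\cap J$ is a clan, then $Y$ is $O(\tau)$-separable in $y$.
\end{lemma}
\begin{proof}See Appendix \ref{appA}.\end{proof}

\begin{theorem}\label{thm:tree}
There is an absolute constant $C_1$ with the following property. If Assumption \ref{as:data} holds, $0<\beta<1/2$ and $\tau=(\beta/n)^{C_1}$, then $\mathcal T$ satisfies Assumption \ref{as:tree} for every $\gamma\ge C_1n\sqrt\beta$.
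\end{theorem}
\begin{proof}See Appendix \ref{appB}.\end{proof}

Running the estimator of Section \ref{sec:given} on $\mathcal T$ gives the main result.

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{as:data} holds, and let $\epsilon,\alpha\in(0,1/2)$.

(i) With $\mathrm{poly}(n,1/\epsilon,\log(1/\alpha))$ observations and time, the procedure returns a circuit $\widehat m$ such that, with probability at least $1-\alpha$,
\[
\E\big|\widehat m(x)-\E[y|x]\big|\le\epsilon .
\]
The polynomial does not depend on the network, on $G$ or on the $p_i$.

(ii) Suppose that $y$ is the output of a read-once threshold formula, flipped independently with probability $\nu<1/2$. On the same event, $I[\widehat m\ge1/2]$ differs from that formula with probability at most $2\epsilon/(1-2\nu)$.
\end{theorem}
\begin{proof}See Appendix \ref{appB}.\end{proof}

\begin{remark}
The tree structure cannot simply be dropped. If local pseudorandom generators exist, intersections of overlapping halfspaces are hard to learn under a product distribution (Daniely and Vardi, 2021).

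Nor can the hidden units be given arbitrary monotone links. Let $S\subseteq[n]$ have size $k$, and let one hidden unit fire with probability $(s+1+(-1)^s/2)/(k+2)$, where $s=\sum_{i\in S}x_i$. This is nondecreasing in $s$. Give that unit weight $k+2$ at the root, give the other covariates weight one, and take $G(t)=t/(n+2)$. Then
\[
\E[y|x]=\frac{\sum_ix_i+1+(-1)^s/2}{n+2}.
\]
Given a label $b=\pm1$ equal to $(-1)^s$ with probability $3/4$, we can simulate $y$ as a Bernoulli variable with mean $(\sum_ix_i+1+b)/(n+2)$. An estimate with $L_1$ error $1/(20(n+2))$ predicts $(-1)^s$ with error at most $1/10$. A polynomial time estimator for this larger class would therefore learn parities with noise.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} extends to covariates that are uniform on $[0,1]^n$. The binary digits of a covariate are independent and enter one unit linearly. Since $y$ is monotone in each covariate, keeping $r$ digits changes a label with probability at most $n2^{-r}$. For $r$ of order $\log(n/(\epsilon\alpha))$, the whole sample therefore agrees, with probability $1-\alpha$, with a sample from a network on $nr$ bits.
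\end{remark}

\section{Conclusions}

Nonoverlapping perceptron networks can be learned in polynomial time from random examples with independent binary covariates, whatever their depth, weights and output link. The estimator is a circuit of lookup tables, and does not recover the weights or the true tree. The exponent of the polynomial is very large, so the result settles the complexity of the problem but is not yet a practical method. Reducing the exponent and allowing general continuous covariates remain open.

\appendix
\counterwithin{lemma}{section}

\section{Lemmas and Proofs}\label{appA}

An \emph{inversion} for a set $X$ with index $\omega$ is the event $\{\omega(a)\le\omega(a'),\ f(a,z)>f(a',z)\}$, where now $a,a',z$ are independent.

\begin{lemma}\label{lem:basic}
(i) If $X$ is $\gamma$-ordered and $\sum_{i\in X\triangle X'}\iota_i\le b$, then $X'$ is $(\gamma+2b)$-ordered. The same holds for modules.

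(ii) If (\ref{ordered}) holds, an inversion has probability at most $2\gamma$. Conversely, if an inversion has probability at most $\gamma$ for some $\omega$, then $X$ is $2\sqrt\gamma$-ordered.
\end{lemma}
\begin{proof}
Let $f'=I[\omega\ge t]$. For (i), replace $x_{X\triangle X'}$ in $f'$ by an independent copy. By (\ref{resample}), the result differs from $y$ with probability at most $\gamma+2b$. Fixing the copy at its best value gives a function of the required form for $X'$.

The first claim of (ii) holds because $f'$ has no inversions. For the converse, fix $z$ and let $\gamma_z$ be the conditional probability of an inversion. For every $t$,
\[
P(\omega\le t,\ f=1\,|\,z)\,P(\omega\ge t,\ f=0\,|\,z)\le\gamma_z .
\]
Let $t(z)$ be the least value of $\omega$ at which the first factor exceeds $\sqrt{\gamma_z}$, or a number above all values if there is none. Then $I[\omega\ge t(z)]$ has conditional error at most $2\sqrt{\gamma_z}$. Now apply Jensen's inequality.
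\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loss}]
For (i), resample the two sets one after the other. For (ii), note that
\[
\E|m_X-\E[y|s]|\le\E|m_X(a)-m_X(a')|\le L(s).
\]

Let $f'=I[\omega\ge t]$ be as in (\ref{ordered}), and define $L'$ and $m'$ from $f'$ as $L$ and $m_X$ are defined from $f$. Then $|L-L'|\le2\gamma$ and $\E|m_X-m'|\le\gamma$. The functions $f'(a,\cdot)$ and $f'(a',\cdot)$ are pointwise comparable. Hence
\[
L'(\widehat m)=\E|m'(a)-m'(a')|\le2\E|m'-\widehat m|,
\]
which proves (iii).

In (iv), $\omega$ is Boolean. Put $D=P(0<t(z)\le1)$. Then $m'-D\omega$ is constant, and every summary $s$ satisfies
\[
L'(s)=2D\,\E\Var(\omega|s)\le D,\qquad \E(m'-\E[m'|s])^2=DL'(s)/2 .
\]
All regression functions lie in $[0,1]$, so for every $l$,
\[
DL'(\widehat m)/2\le\E(m'-\widehat m)^2\le\E(m'-\widehat m_l)^2+O(\gamma)\le DL'(s_l)/2+O(\gamma).
\]
Therefore $L'(\widehat m)-L'(s_l)\le\min\{D,O(\gamma)/D\}=O(\sqrt\gamma)$.
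\end{proof}

For a polynomial $\phi=\sum_T\phi_T\chi_T$, put $\|\phi\|=\sum_T|\phi_T|$. This norm bounds $\sup|\phi|$. It is submultiplicative, because $\chi_i^2=(1-2p_i)\chi_i+p_i(1-p_i)$ has norm at most one.

Every nonempty set $\{w^{\mathrm T}\xi\ge t\}$ can be written as $U_\sigma=\{\sum_iw_i(1-\xi_i)\le\sigma\}$ with $\sigma>0$. Define
\[
\ell_\sigma=1-\sum_i\min\{w_i/\sigma,2\}(1-\xi_i),\qquad
\tilde\ell_\sigma=1-\sum_i(w_i/\sigma)(1-\xi_i).
\]

\begin{lemma}\label{lem:margin}
Let $\xi$ be $\lambda$-balanced.

(i) The function $\ell_\sigma$ is increasing, and $\|\ell_\sigma\|\le1/\lambda$. At every point, either $\ell_\sigma=\tilde\ell_\sigma$ or both are at most $-1$. In particular, $U_\sigma=\{\ell_\sigma\ge0\}$.

(ii) If $\varphi\ge0$ is increasing and vanishes off $U_\sigma$, then $\E[\varphi\ell_\sigma]\ge\lambda^3\E\varphi$.
\end{lemma}
\begin{proof}
The norm is at most $1+4n$. If truncation affects a term with $\xi_i=0$, that term alone contributes $-2$. This proves (i).

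Call a point good if $\ell_\sigma\ge1/(2n)$. At any other point of $U_\sigma$, the coefficients of the zero coordinates sum to more than $1/2$. Raising the coordinate with the largest such coefficient gives a good point. This move does not decrease $\varphi$, and it multiplies the probability of the point by at least $\lambda$. Each good point is reached from at most $n$ points. Hence
\[
\E\varphi\le(1+n/\lambda)\,\E[\varphi I[\text{good}]]\le(1+n/\lambda)\,2n\,\E[\varphi\ell_\sigma]\le\lambda^{-3}\E[\varphi\ell_\sigma].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:uni}]
Let $\delta$ be the maximum in the statement, and assume that $\E\Gamma=0$. Then $|\E[\Gamma\phi]|\le\delta\|\phi\|$ for every $\phi$ of degree at most two.

The set $\{\Gamma\ge0\}$ corresponds to an interval of values of $w^{\mathrm T}\xi$. Let $U_+$ and $U_-$ be the sets of points above and below it, and put $\varphi_\pm=|\Gamma|I[U_\pm]$. Then $\varphi_+$ is increasing, $\varphi_-$ is decreasing, and $\E|\Gamma|=2\E(\varphi_++\varphi_-)$. Lemma \ref{lem:margin} gives an affine function $\ell_+$ for $U_+$ and, applied to the complemented bits, a decreasing affine function $\ell_-$ for $U_-$. For an empty set we use the constant $-1$.

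Since $\Gamma\ell_+\le0$ where $\Gamma\ge0$, we have $\E[\Gamma\ell_+]\le-\E[\varphi_+\ell_+]+\E[\varphi_-|\ell_+|]$. This and its mirror image give
\[
\E[\varphi_-|\ell_+|]\ge\lambda^3\E\varphi_+-\delta/\lambda,\qquad
\E[\varphi_+|\ell_-|]\ge\lambda^3\E\varphi_--\delta/\lambda .
\]
Next, $\Gamma\ell_+\ell_-\ge0$ everywhere. Also, $\varphi_+|\ell_-|$ is increasing and $\varphi_-|\ell_+|$ is decreasing. A second use of Lemma \ref{lem:margin}(ii) gives
\[
\delta/\lambda^2\ge\E[\varphi_+|\ell_-|\ell_+]+\E[\varphi_-|\ell_+|\ell_-]
\ge\lambda^3\big(\lambda^3\E(\varphi_++\varphi_-)-2\delta/\lambda\big).
\]
Thus $\E|\Gamma|\le2\delta(\lambda^{-8}+2\lambda^{-4})\le\lambda^{-9}\delta$.
\end{proof}

\begin{lemma}\label{lem:bal}
Let $\xi$ be $\lambda$-balanced and $h=I[w^{\mathrm T}\xi\ge\theta]$. Suppose that $A$ and $B$ are $\lambda^{27}$-separable in $h$, with $d$ replaced by $2$ in the definition. Then the conclusion of Lemma \ref{lem:gate} holds with $\epsilon=4\lambda$.
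\end{lemma}
\begin{proof}
Write $w^{\mathrm T}\xi=W_A+W_B$. The \emph{row} of $\xi_A$ is the set $\{\xi_B:W_B\ge\theta-W_A\}$. Its probability is $r=P(h=1|\xi_A)$.

\emph{Step 1: many rows are nearly empty.} Let $s_*$ be the least value with $P(W_A\le s_*)\ge\lambda^8$, and let $t^*$ be the greatest value with $P(W_B\ge t^*)\ge\lambda^8$. If $s_*+t^*<\theta$, then $r<\lambda^8$ whenever $W_A\le s_*$, so
\begin{equation}\label{empty}
P(r<\lambda^8)\ge\lambda^8 .
\end{equation}
Otherwise $P(h=0|\xi_B)<\lambda^8$ whenever $W_B\ge t^*$. In that case, complement $h$ and all bits, and interchange $A$ and $B$. This preserves the hypotheses, exchanges $\wedge$ and $\vee$, and yields (\ref{empty}). So we assume (\ref{empty}) and approximate $h$ by a conjunction.

If $\E[h\chi_i]\le\lambda^2$ for all $i\in A$, then by (\ref{resample}) $h$ is within $\lambda$ of an increasing function of $\xi_B$. If $P(r\ge\lambda)<\lambda$, then $h$ is within $2\lambda$ of zero. We exclude both cases, and fix $i\in A$ with $\E[h\chi_i]>\lambda^2$.

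\emph{Step 2: a test function vanishes on most rows.} Form $\ell_\sigma$ from the bits in $B$, and put
\[
c_\sigma=\frac{\E[h\chi_i\ell_\sigma]}{\E[h\chi_i]},\qquad
\Gamma_\sigma=\E[h(\ell_\sigma-c_\sigma)\,|\,\xi_A].
\]
The number $c_\sigma$ is an average of $\ell_\sigma$ with the nonnegative weights $\E[h\chi_i|\xi_B]$. So $|c_\sigma|\le1/\lambda$, it is continuous in $\sigma$, and it tends to $1$ as $\sigma\to\infty$. We claim that
\begin{equation}\label{vanish}
\E|\Gamma_\sigma|\le\lambda^6\qquad\text{whenever }c_\sigma>-1 .
\end{equation}
By Lemma \ref{lem:margin}(i), $\ell_\sigma-c_\sigma$ has the sign of $\tilde\ell_\sigma-c_\sigma$, which increases with $W_B$. As $W_A$ grows, the row gains points in decreasing order of $W_B$. Hence $\Gamma_\sigma$ is a unimodal function of $W_A$.

For $T\subseteq A$ with $1\le|T|\le2$, the product $\E[h\chi_i]\hat\Gamma_\sigma(T)$ is a combination of minors whose coefficients have absolute sum at most $\|\ell_\sigma\|$. Thus $|\hat\Gamma_\sigma(T)|\le\lambda^{24}$, and Lemma \ref{lem:uni} gives $\E|\Gamma_\sigma-\E\Gamma_\sigma|\le\lambda^{15}$. On the event in (\ref{empty}) we have $|\Gamma_\sigma|\le2\lambda^7$. It follows that $|\E\Gamma_\sigma|\le3\lambda^7$, which proves (\ref{vanish}).

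\emph{Step 3: the remaining rows are nearly equal.} Let $s_1$ be the least value for which $E=\{r\ge\lambda,\ W_A\le s_1\}$ has probability at least $\lambda$. Write the row at $W_A=s_1$ as $U=U_{\sigma_1}$, and put $r_1=P(U)$. All rows on $E$ are contained in $U$.

If $c_{\sigma_1}<-1/2$, choose $\sigma>\sigma_1$ with $c_\sigma=-1/2$. Then $\ell_\sigma\ge0$ on $U$, so $\Gamma_\sigma\ge\lambda/2$ on $E$. This contradicts (\ref{vanish}). Hence (\ref{vanish}) applies at $\sigma_1$, and we drop that subscript.

Put $\bar\ell=\E[\ell|U]$, so that $\bar\ell\ge\lambda^3$ by Lemma \ref{lem:margin}(ii). On $U$, $\ell$ is an increasing function of $W_B$. Therefore $\Gamma\ge r(\bar\ell-c)$ on $E$, and (\ref{vanish}) gives $\bar\ell-c\le\lambda^4$. When $W_A\ge s_1$, the row contains $U$, and $\ell<0$ off $U$. So
\[
\Gamma\le\bar\ell r_1-cr=(\bar\ell-c)r-\bar\ell(r-r_1)\le\lambda^4-\lambda^3(r-r_1).
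\]
It follows that $\E[(r-r_1)I[W_A\ge s_1]]\le\lambda+\lambda^3$. The choice of $s_1$ gives $P(h=1,W_A<s_1)\le2\lambda$. Thus $h$ is within $4\lambda$ of $I[W_A\ge s_1]\wedge I[\xi_B\in U]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gate}]
Put $\lambda=(\epsilon/10n)^2$. Call a bit rare if one of its values has probability below $\lambda$, and let $\zeta_i$ indicate that value. Let $h'$ be $h$ with every rare bit fixed at its likely value. Then $P(h\ne h')\le n\lambda$, and the remaining bits are $\lambda$-balanced. Since $(n+4)\lambda\le\epsilon$, it suffices to check that $h'$ satisfies the hypothesis of Lemma \ref{lem:bal}.

Let $N_A$ be the sum of the $\zeta_i$ over the rare bits in $A$, and put $\Pi_A=\sum_{j=0}^{53}(-1)^j\binom{N_A}{j}$. This polynomial has degree at most $53$, and norm at most $(3n)^{53}$ because $\|\zeta_i\|\le2$. Bonferroni's inequality gives
\[
\E\big|\Pi_A-I[N_A=0]\big|\le\E\binom{N_A}{54}\le(n\lambda)^{54}\le e:=10^{-54}\lambda^{27}.
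\]
Define $N_B$ and $\Pi_B$ in the same way, and put $\pi=P(N_A=N_B=0)\ge1/2$. For sets $T_1\subseteq A$ and $T_2\subseteq B$ of non-rare bits,
\[
\big|\E[h\,(\chi_{T_1}\Pi_A)(\chi_{T_2}\Pi_B)]-\pi\hat h'(T_1\cup T_2)\big|\le3e .
\]
If $1\le|T_1|\le2$ and $|T_2|\le2$, both bracketed polynomials have degree at most $d$, and the first has no constant term. A minor is linear in each of its two row functions and two column functions. Hence the minors for $h'$ are at most $4(\delta(3n)^{212}+14e)$ in absolute value. This is at most $\lambda^{27}$, since $\delta\le\lambda^{150}$ and $3n\le\lambda^{-1/2}$. The same argument applies with $A$ and $B$ interchanged.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clan}]
(i) The case $v=o$ is trivial. Otherwise $y=y_0+g_v(y_1-y_0)$, where $y_0$ and $y_1$ do not depend on $x_{M_v}$. By independence,
\[
\Phi(T)=\Psi_0(T\setminus M_v)+\Psi_1(T\setminus M_v)\Psi_2(T\cap M_v)
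\]
for some set functions $\Psi_0,\Psi_1,\Psi_2$. Let $i\in J_v$ and $k\in J\setminus J_v$. The difference of $\Psi_2$ in $i$ cancels from $\kappa_{ik}(T)$, so $\kappa_{ik}(T)$ does not depend on $i$.

(ii) Put $Z=Y\cap J$. For $T_1\subseteq Z$ and $T_2\subseteq J\setminus Z$ of size at most $d$, and $i\in Z$, let
\[
\rho_i(T_1,T_2)=\Phi_i(T_1\cup T_2)/\Phi_i(T_1).
\]
This is a product of at most $d$ factors $\Phi_i(T\cup\{k\})/\Phi_i(T)=1+\Phi_k(T)\kappa_{ik}(T)$ with $k\in T_2$. By (\ref{tilt}) and the clan property, $\rho_i$ is bounded and varies with $i\in Z$ by only $O(\tau)$. Moreover, $\rho_i$ is unchanged when $i$ is deleted from $T_1$. Delete the elements of $T_1$ one at a time, each time switching the index to the element being deleted. This gives $\rho_i(T_1,T_2)=\rho(T_2)+O(\tau)$ for a bounded function $\rho$. Telescoping over $T_1$ now yields
\[
\Phi(T_1\cup T_2)-\Phi(T_2)=\rho(T_2)\big(\Phi(T_1)-\Phi(\emptyset)\big)+O(\tau).
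\]
Since $\hat y(T)=2^{|T|}\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}\Phi(T')$, we obtain for nonempty $T_1$
\[
\hat y(T_1\cup T_2)=\rho'(T_2)\hat y(T_1)+O(\tau),
\]
where $\rho'$ is bounded. If $T$ contains some $l\notin J$, then $|\hat y(T)|\le\iota_l\le2\tau$. So the last display extends to $T_1\subseteq Y$ and $T_2\subseteq[n]\setminus Y$, on setting $\rho'(T_2)=0$ when $T_2\not\subseteq J$. All minors are therefore $O(\tau)$.
\end{proof}

\section{Proofs of Theorems}\label{appB}

\subsection*{Proof of Theorem \ref{thm:given}}
\begin{proof}
The procedure makes polynomially many compressions and estimates. We work on the event that all of them meet their tolerances. Let $\eta=O(\sqrt\gamma)$ be at least $6\gamma$ and at least the error term of Lemma \ref{lem:loss}(iv). For a set $X$ with summary $s$, put $\Lambda(X)=(L(s)+\eta)/|X|$.

\emph{Pooling.} Suppose that every union of $X_1,\dots,X_r$ is $\gamma$-ordered. By Lemma \ref{lem:loss}(i)--(iii), compressing a pair $(s',s'')$ gives a summary $s$ with $L(s)+\eta\le2(L(s')+\eta)+2(L(s'')+\eta)$. The depth bound in the definition of pooling then gives
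\begin{equation}\label{pool}
\Lambda(X)\le2\sum_j\Lambda(X_j).
\end{equation}

\emph{One heavy path.} Let $k\ge1$ and $N=|S_0|$. Let $Q_j$ be the sum of $\Lambda(C)$ over the light children $C$ of $S_{j-1}$, and put $Q=\sum_jQ_j$. Note that $NQ_j\ge\eta$. Assumption \ref{as:tree}(i) and (\ref{pool}) give $\Lambda(R_j)\le2Q_j$.

For $j<k$, let $l$ be the first index after $j$ such that $S_l$ is a $\gamma$-module. It exists because $S_k$ is a singleton. By Assumption \ref{as:tree}(ii), (\ref{pool}) applies to the pool of $R_{j+1},\dots,R_{l-1}$. Hence
\begin{equation}\label{triple}
L(s_{j,l})\le L(s_l)+4N\sum_{j<i\le l}Q_i .
\end{equation}
If $S_j$ is itself a $\gamma$-module, Lemma \ref{lem:loss}(iv) gives $L(s_j)\le L(s_{j,l})+\eta$. Starting from $L(s_k)=0$, we get $L(s_j)\le5N\sum_{i>j}Q_i$ at every $\gamma$-module on the path.

Now apply (\ref{triple}) with $j=0$, followed by Lemma \ref{lem:loss}(ii). Some candidate $\widehat m_{0,l}$ is within $5NQ$ of $m_{S_0}$ in $L_1$. Its criterion in Step 3 is then at most $5NQ$, so that of the selected candidate is at most $5NQ+2\gamma$. Testing against the sign of their difference shows that the two candidates are within $10NQ+2\gamma$. The selected candidate is therefore within $16NQ$ of $m_{S_0}$. Since $S_0$ is $\gamma$-ordered, Lemma \ref{lem:loss}(iii) gives $\Lambda(S_0)\le34Q$.

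\emph{Induction.} We claim that $\Lambda(S_0)\le\eta|S_0|^7$ for every head. This holds for singletons. The light children along a path are disjoint and have size at most $N/2$. By induction, $Q\le\eta N(N/2)^6=\eta N^7/64$, which proves the claim. At the root, $\E|\widehat m-m_J|\le16NQ\le\eta n^8$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:tree}}
\begin{proof}
Put $J^*=\{i:\iota_i\ge\beta\}\subseteq J$ and $X^*=X\cap J^*$. Lemma \ref{lem:basic}(i) gives two facts.
\begin{itemize}
\item[(a)] If $X^*$ is a union of sets $M_c^*$ over children $c$ of one node, then $X$ is $2n\beta$-ordered.
\item[(b)] If $|X^*|\le1$, or $X^*=M_c^*$ for some $c\ne o$, then $X$ is a $2n\beta$-module.
\end{itemize}
By (b), Assumption \ref{as:tree}(i) holds at the nodes $S$ of $\mathcal T$ with $|S^*|\le1$. Fix a node $S$ with $|S^*|\ge2$, and let $v(S)$ be the lowest node of the network whose leaves contain $S^*$.

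\emph{Step 1: the children of $S$.} If $c$ is a child of $v(S)$ and $M_c$ meets $S^*$, then the clan $J_c$ meets $S$ and does not contain it. As $S$ is strong, $J_c\subsetneq S$. So $S^*$ is a union of sets $M_c^*$ over children of $v(S)$.

Call a child $C$ of $S$ \emph{buried} if $\emptyset\ne C^*\subsetneq M_c^*$ for some child $c$ of $v(S)$. Each $J_c$ that meets $C$ contains it or is contained in it. Hence, if $C$ is not buried, $C^*$ is a union of sets $M_c^*$ over children of $v(S)$.

Suppose that $C$ is buried, so that $C\subsetneq J_c\subsetneq S$. Any clan that contains $C$ and lies in $S$ is a union of children of $S$, because those children are strong. Applying this to $J_c$ shows that $S$ is complete.

\emph{Step 2: a buried child sits at a conjunction or a disjunction.} Let $v'$ be the lowest node with $M_{v'}^*\supsetneq C^*$. It is a hidden unit at or below $c$, and $J_{v'}$ is a union of children of $S$. Let $A$ be the set of children of $v'$ whose leaves meet $C$, and let $B$ be the set of its other children. Let $Y$ and $Y'$ be the sets of leaves below $A$ and $B$.

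Either $Y\cap J=C$, or $A$ is a single node $c'$ with $J_{c'}\supsetneq C$. In the latter case $M_{c'}^*=C^*$, by the choice of $v'$. In both cases $C\subseteq Y$, $Y^*=C^*$, and $Y\cap J$ and $Y'\cap J$ are nonempty unions of children of $S$. They are therefore clans, and by Lemma \ref{lem:clan}(ii) both $Y$ and $Y'$ are $O(\tau)$-separable in $y$. Fix $i\in C^*$ and $j\in Y'\cap J^*$.

We transfer separability to the threshold function $h$ computed by $v'$ from the independent bits $g_b$, $b\in\mathrm{ch}(v')$. Resampling all leaves in (\ref{resample}) gives $\Var(g_b)\le\sum_{l\in M_b}\Cov(g_b,x_l)$. So some leaf $l(b)\in M_b$ satisfies
\[
\E[\chi_{l(b)}|g_b]=t_b(g_b-\E g_b),\qquad t_b=\Cov(g_b,x_{l(b)})/\Var(g_b)\ge1/n .
\]
Let $D$ be the probability that switching $g_{v'}$ changes $y$. Then $D\ge\iota_i\ge\beta$. For nonempty $T\subseteq\mathrm{ch}(v')$,
\[
\hat y(\{l(b):b\in T\})=D\,\hat h(T)\prod_{b\in T}t_b .
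\]
Thus $A$ and $B$ are $O(\tau n^{4d}\beta^{-2})$-separable in $h$. Put $\epsilon_1=\beta^3/20$. If $C_1$ is large enough, then $\tau\le\epsilon_1$ and Lemma \ref{lem:gate} applies with $\epsilon=\epsilon_1$. So $g_{v'}$ is within $\epsilon_1$ of $g\wedge g'$ or of $g\vee g'$, for increasing Boolean functions $g(x_Y)$ and $g'(x_{Y'})$.

\emph{Step 3: a buried child switches off the rest of $S$.} Take the case $g\wedge g'$. Let $\tilde y$ be the response when $g_{v'}$ is replaced by $g\wedge g'$, and put $\tilde\iota_k=\E[\tilde y\chi_k]$. Then $\tilde y$ is increasing, depends on $x_Y$ only through $g$, and differs from $y$ with probability at most $\epsilon_1$. In particular, $\Cov(g,x_i)\ge\tilde\iota_i\ge\beta/2$ and $\tilde\iota_j\ge\beta/2$.

Put $q=\E g$ and $t=\Cov(g,x_i)/\Var(g)$, so that $t\ge t(1-q)\ge\beta/2$. For $k\notin Y$, let $e_k=\E[\tilde y(1-g)\chi_k]\ge0$. Then
\begin{equation}\label{veto}
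\E[\tilde y\chi_i\chi_k]=t\,\E[\tilde y(g-q)\chi_k]=t\big((1-q)\tilde\iota_k-e_k\big).
\end{equation}
We have $e_j=0$, since $\tilde y$ does not depend on $x_j$ when $g=0$.

Let $k\in S\setminus Y$. Since $S$ is complete, $\{i,k\}$ and $\{i,j\}$ have the same color. Now $\kappa_{ik}(\emptyset)=\hat y(\{i,k\})/(\iota_i\iota_k)$, so
\[
|\hat y(\{i,j\})\iota_k-\hat y(\{i,k\})\iota_j|\le\tau .
\]
Passing from $y$ to $\tilde y$ changes the left side by at most $4\epsilon_1$. By (\ref{veto}), it turns the left side into $te_k\tilde\iota_j$. Hence $e_k\le20\epsilon_1/\beta^2=\beta$.

Equation (\ref{veto}) also gives $\hat y(\{i,j\})\ge\beta^2/4-\epsilon_1>\tau$, so $\kappa_{ij}(\emptyset)>\tau$. Therefore $\kappa(\emptyset)$ is positive on all pairs joining different children of $S$. In the case $g\vee g'$, the same argument with $y$ and all covariates complemented shows that it is negative on all these pairs. So all buried children of $S$ fall under the same case. Being ordered and being a module are preserved by complementation, so we may assume that this case is the conjunction.

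The covariates in $Y\setminus C$ lie outside $J^*$. Fix them inside $g$ and $\tilde y$ at an independent random value, and call the results $g_C$, $\tilde y_C$ and $e_{k,C}$. By (\ref{resample}), some choice of the value gives
\[
P(y\ne\tilde y_C)+\sum_{k\in S\setminus Y}e_{k,C}\le(2n\beta+\epsilon_1)+n\beta\le4n\beta .
\]
Thus $C$ is a $4n\beta$-module with index $g_C(x_C)$. Applying (\ref{resample}) to $\tilde y_C$ conditionally on $x_C$, we also get, for every $V\subseteq S\setminus C$,
\begin{equation}\label{off}
P(g_C=0\text{ and resampling }x_V\text{ changes }y)\le8n\beta .
\end{equation}

\emph{Step 4: Assumption \ref{as:tree}(i).} Let $X$ be a union of children of $S$, and let $X_0$ be the union of those that are not buried. By Step 1 and (a), $X_0$ is $2n\beta$-ordered, with index $\omega_0$ say. Set $\omega=\omega_0$ if $g_C=1$ for all buried $C\subseteq X$. Otherwise set $\omega$ equal to a constant below all values of $\omega_0$. Consider an inversion $(a,a',z)$ for $X$.

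Suppose first that $g_C(a)=0$ for some buried $C\subseteq X$. Let $a''$ agree with $a$ on $C$ and with $a'$ elsewhere. If $f(a,z)\ne f(a'',z)$, the event in (\ref{off}) occurs with $V=X\setminus C$. If not, then $f(a'',z)>f(a',z)$, which is an inversion for $C$.

Otherwise $g_C(a)=g_C(a')=1$ for all buried $C\subseteq X$, and $\omega_0(a)\le\omega_0(a')$. Pass from $a$ to $a'$ one block at a time in a fixed order, the blocks being $X_0$ and the buried children. Some step lowers $f$, and that step is an inversion for its block.

By (\ref{off}) and Lemma \ref{lem:basic}(ii), each of these $O(n)$ events has probability $O(n\beta)$. The converse part of Lemma \ref{lem:basic}(ii) shows that $X$ is $O(n\sqrt\beta)$-ordered.

\emph{Step 5: Assumption \ref{as:tree}(ii).} Let $S_0\supset\dots\supset S_k$ be a path as in the assumption, with $k\ge1$ and $\gamma\ge4n\beta$. By (b), $|S_j^*|\ge2$ for all $j$. By Step 3, $S_1$ is not buried. So $S_1^*$ is a union of sets $M_c^*$ over children of $v(S_0)$, and by (b) at least two of these sets are nonempty. Hence $v(S_1)=v(S_0)$. By induction, every $S_j^*$ is a union of sets $M_c^*$ over children of this one node. The same is then true of any union of the differences $S_{j-1}^*\setminus S_j^*$, and (a) completes the proof.
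\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
\begin{proof}
Choose $\gamma$ to be a small constant multiple of $\epsilon^2/n^{16}$, so that the bound in Theorem \ref{thm:given} is at most $\epsilon/2$. Put $\beta=(\gamma/(C_1n))^2$ and $\tau=(\beta/n)^{C_1}$. All three are inverse polynomial in $n/\epsilon$. Build $\mathcal T$ and run the estimator of Section \ref{sec:given}, allowing each stage failure probability $\alpha/2$. Theorems \ref{thm:given} and \ref{thm:tree} give $\E|\widehat m-m_J|\le\epsilon/2$. By (\ref{resample}),
\[
\E\big|m_J-\E[y|x]\big|\le2\sum_{i\notin J}\iota_i\le4n\tau\le\epsilon/2 .
\]
This proves (i). In (ii), $\E[y|x]$ takes the values $\nu$ and $1-\nu$. A misclassification at $x$ forces $|\widehat m(x)-\E[y|x]|\ge1/2-\nu$, and Markov's inequality gives the bound.
\end{proof}

\end{document}
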